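# Connectedness and order-completeness for models of the lambda calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a single equation between λ-terms which is consistent with the extensional λ-calculus but holds in no non-trivial connected ordered model, hence in none with a bottom element. This answers a question of Honsell and Plotkin. An earlier answer by Carraro and Salibra rests on two subtractive equations, which we prove inconsistent. More generally, no non-trivial combinatory algebra is $n$-subtractive or has generalised Mal'cev operations. We use this to disprove Plotkin's conjecture on absolutely unorderable combinatory algebras and to settle Selinger's order-incompleteness problem: every consistent λ-theory is the theory of an ordered model without maximal or minimal elements.

## Introduction

The familiar models of the untyped λ-calculus descend from Scott's construction. They are *pointed* partial orders, that is, they have a least element, and application is monotone. Honsell and Ronchi Della Rocca [6] found a λ-theory which is not the theory of any Scott model. Salibra [11] extended this to all ordered models with finitely many connected components. Two further problems concern the reach of order-theoretic semantics.

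The first is the *equational consistency* problem of Honsell and Plotkin [5]. Must a consistent finite set of equations hold in some non-trivial Scott model, or at least in a non-trivial pointed ordered model? Salibra's theorem does not decide this, because the model may now satisfy additional equations.

The second is Selinger's *order-incompleteness* problem [12]. Is there a consistent λ-theory which is not the theory of any model with a non-discrete order? Its algebraic counterpart is Plotkin's conjecture [10] that some non-trivial combinatory algebra is *absolutely unorderable*, meaning that it embeds in no non-discretely ordered one. Selinger reduced these questions to the consistency, for some $n\ge2$, of the Hagemann–Mitschke identities [4]

$$x=m_1(x,y,y),\qquad m_i(x,x,y)=m_{i+1}(x,y,y)\ \ (1\le i\le n-2),\qquad m_{n-1}(x,x,y)=y. \tag{M}$$

Plotkin and Simpson excluded $n=2$, and Plotkin and Selinger excluded $n=3$ (see [12]). To our knowledge all cases $n\ge4$ have remained open.

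Carraro and Salibra [3] approached both problems through the *subtractive equations* $\Theta xx=\Omega$ and $\Theta x\Omega=x$, where $\Theta$ is a certain unsolvable term. These make $\Omega$ incomparable with every other element, so they have no non-trivial connected ordered model. The main theorem of [3] asserts that they are consistent. **That assertion is false** (Proposition 2.1), so the first problem also needs a new solution. We settle both problems.

**Theorem A.** *There is a single equation between closed λ-terms, consistent with $\lambda\beta\eta$, which has no non-trivial connected ordered model. It belongs to a consistent λ-theory $\mathcal T$ such that closed terms not equated by $\mathcal T$ lie in different components of every non-trivial ordered model of $\mathcal T$.*

**Theorem B.** *No non-trivial combinatory algebra is absolutely unorderable. Every consistent λ-theory is the theory of an ordered model without maximal or minimal elements. It is also the theory of a non-discrete $\omega$-complete model with continuous application.*

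Thus equations can disconnect all closed terms from one another, but they can never isolate a point.

The proof of Theorem A measures equational proofs by their length, following Jacopini [7]. Lower bounds on this length come from a family of interpretations in which the meaning of $\Omega$ is prescribed. These adapt the method of Baeten and Boerboom [1] to preordered webs like those of Krivine [8]. We also use Salibra's idea [11] of shrinking distances in a connected order, and a self-referential argument in the style of Visser [14]. The proof of Theorem B combines nested fixed points, as used by Plotkin and Simpson, with a procedure for shortening paths.

Section 1 fixes notation. Section 2 develops a consistency criterion, which Section 3 applies to prove Theorem A. Section 4 excludes $n$-subtractivity and the identities (M) for all $n$. Section 5 derives Theorem B.

## 1. Preliminaries

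### 1.1. Orderings and tolerances

The *connected components* of a poset are the classes of the equivalence relation generated by its order. The order is *discrete* if it is equality. An algebra is *trivial* if it has one element. Its *polynomials* are the operations defined by terms with parameters from the algebra.

A *tolerance* on an algebra is a reflexive and symmetric relation compatible with the operations. We regard it as a graph, with distances in $\mathbb N\cup\{\infty\}$. The distance between two tuples is the maximum of the distances between corresponding entries. Polynomials do not increase distances.

### 1.2. Combinatory algebras

A combinatory algebra has a binary application and elements $K,S$ satisfying $Kxy=x$ and $Sxyz=xz(yz)$. Variables can be abstracted from its polynomials. It is *ordered* if it carries a partial order making application monotone. In that case, lying in the same component is a congruence.

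**Lemma 1.1.** *In a combinatory algebra, every finite system $x_j=t_j(x_1,\dots,x_k)$, $1\le j\le k$, with polynomial right-hand sides has a solution. So does every finite system of recursive definitions $\forall\vec y\ \ f_j\vec y=t_j(\vec f,\vec y)$.*

*Proof.* Choose $w_j$ such that $w_j\vec a=t_j(a_1\vec a,\dots,a_k\vec a)$ for all $\vec a$, and put $x_j=w_j\vec w$. For the second statement, first abstract $\vec y$. ∎

### 1.3. Lambda calculus and its models

We follow [2]. Terms contain no constants. We write

$$\mathsf I\equiv\lambda x.x,\quad \mathsf T\equiv\lambda xy.x,\quad \mathsf F\equiv\lambda xy.y,\quad \Delta\equiv\lambda x.xx,\quad \Omega\equiv\Delta\Delta,$$

and $\underline n$ for the $n$-th Church numeral. A λ-theory is inconsistent exactly when it equates $\mathsf T$ and $\mathsf F$.

We use the following facts from [2, §5.2]. The λ-algebras are axiomatised over combinatory algebras by closed equations, and their homomorphisms preserve the denotations of closed terms. A *model*, or λ-model, is a λ-algebra satisfying $(\forall c.\ ac=bc)\Rightarrow\mathbf 1a=\mathbf 1b$, where $\mathbf 1\equiv\lambda xy.xy$. The theory of a model is determined by its closed equations. The open term model $\mathcal M_{\mathcal T}$ of a λ-theory $\mathcal T$ has theory $\mathcal T$.

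An ordered λ-algebra is *order-extensional* if $(\forall c.\ ac\le bc)\Rightarrow\mathbf 1a\le\mathbf 1b$. By antisymmetry it is then a model.

## 2. On the consistency of non-linear equations

### 2.1. The subtractive equations

**Proposition 2.1.** *For every closed term $\Theta$, the equations $\Theta xx=\Omega$ and $\Theta x\Omega=x$ are jointly inconsistent with $\lambda\beta$.*

*Proof.* Let $z$ be a variable. Choose fixed points $G$ and $V$ with $Gxy=_\beta\Theta x(Gyx)$ and $V=_\beta GzV$. The two equations give

$$GVz=\Theta V(GzV)=\Theta VV=\Omega,\qquad V=GzV=\Theta z(GVz)=\Theta z\Omega=z.$$

Therefore $\Omega=GVz=Gzz=GzV=z$. ∎

The gap in [3] is in the proof-substitutability lemma of its Section 2.3. A reduction is replayed there with $\mathsf I$ in place of $\lambda x.\Theta x\Omega$. This replacement can destroy the side condition $M=N$ of a step $\Theta MN\to\Omega$.

### 2.2. Distances and valuations

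Let $\mathbb L$ be the countable set of all λ-terms, open or closed, modulo $\beta\eta$. Fix a set $E$ of equations. Let $\bar E$ consist of the pairs $(\lambda\vec x.M,\lambda\vec x.N)$, where $M=N$ or $N=M$ belongs to $E$ and $\vec x$ lists its free variables. Write $t\mathrel R t'$ if, in $\mathbb L$,

$$t=GP_1\cdots P_k\quad\text{and}\quad t'=GQ_1\cdots Q_k \tag{1}$$

for some term $G$, some $k\ge0$ and some $(P_i,Q_i)\in\bar E$.

The relation $R$ is a tolerance. It is also preserved by abstraction, since the $P_i,Q_i$ are closed. Its transitive closure is therefore the extensional λ-theory generated by $E$. Let $d$ be its distance, and put

$$L=d(\mathsf T,\mathsf F)\ge1.$$

Then $E$ is consistent with $\lambda\beta\eta$ if and only if $L=\infty$. All distances are at most $L$, because $\mathsf Ttu=t$ and $\mathsf Ftu=u$. Distinct numerals are at distance exactly $L$, because some term sends them to $\mathsf T$ and $\mathsf F$.

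**Definition 2.2.** Suppose that each side of each equation in $E$ is $\mathsf T$, $\mathsf F$, or of the form $\Omega M_1M_2M_3$. For $\kappa>0$, a *$\kappa$-valuation* for $E$ is a map $\varphi:\mathbb L^3\to[0,1]$ such that:

1. $|\varphi(\vec t)-\varphi(\vec u)|\le\kappa\,d(\vec t,\vec u)$ for all $\vec t,\vec u$;
2. both sides of every substitution instance of an equation in $E$ have the same value, where $\mathsf T$ has value $0$, $\mathsf F$ has value $1$, and $\Omega\vec t$ has value $\varphi(\vec t)$.

It suffices to give such a map $\varphi_0$ on the triples occurring in (2). McShane's formula [9], $\varphi(\vec t)=\min\{1,\inf_{\vec u}(\varphi_0(\vec u)+\kappa d(\vec u,\vec t))\}$, then extends it.

For the rest of this section we fix $E$ and a $\kappa$-valuation $\varphi$.

### 2.3. A family of interpretations

Call a set *small* if its cardinality is at most $2^{\aleph_0}$. We generate *tokens* and *types* by simultaneous induction:

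- a token is an infinite sequence $(t_1,A_1)(t_2,A_2)\cdots$ with $t_i\in\mathbb L$ and $A_i$ types;
- for every small set $b$ of tokens, the formal expressions $[b]$ and $\langle b\rangle$ are types.

The induction starts from $b=\emptyset$ and closes at stage $(2^{\aleph_0})^+$. We write $(t,A)\alpha$ for the token with first entry $(t,A)$ and tail $\alpha$. Each type has a small set of tokens as its *content*:

$$|[b]|=b,\qquad |\langle b\rangle|=\{(t,\langle b\rangle)\beta:\ t\in\mathbb L,\ \beta\in b\}.$$

Let $\le$ be the largest relation on tokens such that $(t_i,A_i)_i\le(u_i,B_i)_i$ implies, for every $i$, that $t_i=u_i$ and that each element of $|B_i|$ is $\le$ some element of $|A_i|$. This is the greatest fixed point of a monotone operator. Equality and ${\le}\circ{\le}$ satisfy the same condition, so $\le$ is a preorder. Writing $\downarrow$ for downward closure, we have

$$(t,A)\alpha\le(u,B)\beta\iff t=u,\ \ |B|\subseteq{\downarrow}|A|,\ \ \alpha\le\beta. \tag{2}$$

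For real $r>0$, let $W_r$ be the set of tokens $(t_1,A_1)\cdots(t_5,A_5)\alpha$ such that

$$\big(\varphi(t_1,t_2,t_3)<r\ \text{ and }\ \alpha\in{\downarrow}|A_4|\big)\quad\text{or}\quad\big(1-\varphi(t_1,t_2,t_3)<r\ \text{ and }\ \alpha\in{\downarrow}|A_5|\big).$$

By (2), $W_r$ is downward closed.

The *$r$-tokens* and *$r$-types* are generated by the same induction, except that $\langle b\rangle$ may be formed only when $b\subseteq W_r$. Let $\Gamma_r$ be the set of $r$-tokens. It includes the content of every $r$-type. Put ${\downarrow_r}b=\Gamma_r\cap{\downarrow}b$, and let $\mathcal D_r$ be the set of downward closed subsets of $\Gamma_r$. For $X,Y\in\mathcal D_r$ and $t\in\mathbb L$, define

$$X\cdot(t,Y)=\{\alpha:\ (t,A)\alpha\in X\text{ for some }A\text{ with }|A|\subseteq Y\}.$$

A function thus receives both the $\beta\eta$-class of its argument and the meaning of that argument. For a substitution $\sigma:\mathrm{Var}\to\mathbb L$ and an environment $\rho:\mathrm{Var}\to\mathcal D_r$, put

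$$\begin{aligned}
[\![x]\!]^r_{\sigma,\rho}&=\rho(x),\\
[\![MN]\!]^r_{\sigma,\rho}&=[\![M]\!]^r_{\sigma,\rho}\cdot(N\sigma,[\![N]\!]^r_{\sigma,\rho}),\\
[\![\lambda x.M]\!]^r_{\sigma,\rho}&=\{(t,A)\alpha\in\Gamma_r:\ \alpha\in[\![M]\!]^r_{\sigma[x:=t],\,\rho[x:={\downarrow_r}|A|]}\}.
\end{aligned}$$

We omit the subscripts when $\sigma$ is the identity and $\rho$ is constantly empty.

**Lemma 2.3.** *The set $[\![M]\!]^r_{\sigma,\rho}$ belongs to $\mathcal D_r$ and depends only on the $\beta\eta$-class of $M$.*

*Proof.* By induction on $M$, using (2), this set belongs to $\mathcal D_r$, is monotone in $\rho$, and depends only on the values of $\sigma,\rho$ at the free variables of $M$. Two more inductions give:

(a) each token of $[\![M]\!]^r_{\sigma,\rho[x:=Y]}$ belongs to $[\![M]\!]^r_{\sigma,\rho[x:={\downarrow_r}b]}$ for some small $b\subseteq Y$;

(b) $[\![M[N/x]]\!]^r_{\sigma,\rho}=[\![M]\!]^r_{\sigma[x:=N\sigma],\,\rho[x:=Y]}$, where $Y=[\![N]\!]^r_{\sigma,\rho}$.

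The application case of (a) uses that contents are small and that a small union of small sets is small.

By monotonicity and (a), taking $A=[b]$,

$$[\![\lambda x.M]\!]^r_{\sigma,\rho}\cdot(t,Y)=[\![M]\!]^r_{\sigma[x:=t],\,\rho[x:=Y]}.$$

Together with (b), this validates $\beta$.

If $x$ is not free in $M$, an $r$-token $(t,A)\alpha$ belongs to the interpretation of $\lambda x.Mx$ exactly when that of $M$ contains some $(t,B)\alpha$ with $|B|\subseteq{\downarrow}|A|$. By (2), this holds exactly when the interpretation of $M$ contains $(t,A)\alpha$. This validates $\eta$.

Finally, the defining clauses use a subterm only through its interpretations and its $\beta\eta$-class. Both rules are therefore valid in every context. ∎

**Lemma 2.4.** *$[\![\Omega]\!]^r=W_r\cap\Gamma_r$.*

*Proof.* Put $X=[\![\Delta]\!]^r$, so that $[\![\Omega]\!]^r=X\cdot(\Delta,X)$. By the definitions and (2), an $r$-token $(t,A)\alpha$ belongs to $X$ if and only if

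$$\text{some }(t,B)\beta\in|A|\text{ satisfies }|B|\subseteq{\downarrow}|A|\text{ and }\alpha\le\beta. \tag{3}$$

Let $\alpha\in W_r\cap\Gamma_r$ and $A=\langle\{\alpha\}\rangle$. For every $t$, the token $(t,A)\alpha$ lies in $|A|$ and is its own witness in (3). Hence $|A|\subseteq X$ and $(\Delta,A)\alpha\in X$, which gives $\alpha\in[\![\Omega]\!]^r$.

Conversely, suppose $(\Delta,A)\alpha\in X$ and $|A|\subseteq X$. We show $\alpha\in W_r$ by induction on the generation of $A$. Take $(\Delta,B)\beta\in|A|$ as in (3). Then $(\Delta,B)\beta\in X$ and $|B|\subseteq X$. If $A=\langle b\rangle$, then $\beta\in b\subseteq W_r$. If $A=[b]$, then $B$ was generated before $A$, and $\beta\in W_r$ by induction. In both cases $\alpha\le\beta$ gives $\alpha\in W_r$. ∎

**Lemma 2.5.** *If $0<r\le1$ and $(P,Q)\in\bar E$, then $[\![P]\!]^r=[\![Q]\!]^r$.*

*Proof.* An $r$-token $(t,A)(u,B)\alpha$ lies in $[\![\mathsf T]\!]^r$ exactly when $\alpha\in{\downarrow}|A|$, and in $[\![\mathsf F]\!]^r$ exactly when $\alpha\in{\downarrow}|B|$. Put $v=\varphi(M_1\sigma,M_2\sigma,M_3\sigma)$. For every $r>0$, Lemma 2.4 gives

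$$[\![\Omega M_1M_2M_3]\!]^r_{\sigma,\rho}=\{\gamma\in[\![\mathsf T]\!]^r: v<r\}\ \cup\ \{\gamma\in[\![\mathsf F]\!]^r: 1-v<r\}. \tag{4}$$

For fixed $r$ this set depends only on $v$. When $0<r\le1$, it is $[\![\mathsf T]\!]^r$ for $v=0$ and $[\![\mathsf F]\!]^r$ for $v=1$. So the two sides of an equation in $E$ have equal interpretations for all $\sigma,\rho$, and the same follows for their closures. ∎

### 2.4. The consistency criterion

Lemma 2.5 does not yet give a model of $E$, since a context can distinguish the $\beta\eta$-classes of $P$ and $Q$. We compensate for one step of $R$ by raising $r$ to $r+\kappa$. Define $\theta$ on types and on sets of tokens by recursion:

$$\theta[b]=[\theta b],\qquad\theta\langle b\rangle=\langle\theta b\rangle,\qquad \theta b=\{(t'_i,\theta A_i)_i:\ (t_i,A_i)_i\in b,\ t_i\mathrel R t'_i\text{ for all }i\}.$$

Since $\mathbb L$ is countable, $\theta$ preserves smallness.

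**Lemma 2.6.** *We have $|\theta A|=\theta|A|$, $\ \theta{\downarrow}b\subseteq{\downarrow}\theta b$, $\ \theta W_r\subseteq W_{r+\kappa}$ and $\theta\Gamma_r\subseteq\Gamma_{r+\kappa}$.*

*Proof.* The first claim follows from the definitions, using reflexivity of $R$ when $A=\langle b\rangle$.

For the second, relate $(t'_i,\theta A_i)_i$ to $(t'_i,\theta B_i)_i$ whenever $(t_i,A_i)_i\le(t_i,B_i)_i$ and $t_i\mathrel Rt'_i$ for all $i$. An element of $|\theta B_i|=\theta|B_i|$ comes from some $\gamma\in|B_i|$ by a choice of neighbouring terms. There is $\delta\in|A_i|$ with $\gamma\le\delta$. The same choice applied to $\delta$ yields a related element of $|\theta A_i|$. Our relation thus satisfies the condition defining $\le$, and is contained in $\le$.

The third claim follows from the first two, because one step of $R$ in each coordinate changes $\varphi$ by at most $\kappa$. The fourth follows from the third by induction on tokens and types. ∎

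**Lemma 2.7.** *If $0<r\le1$ and $t\mathrel Rt'$, then $\theta[\![t]\!]^r\subseteq[\![t']\!]^{r+\kappa}$.*

*Proof.* We first show by induction on $M$ that

$$\theta[\![M]\!]^r_{\sigma,\rho}\subseteq[\![M]\!]^{r+\kappa}_{\sigma',\rho'} \tag{5}$$

whenever $\sigma(x)\mathrel R\sigma'(x)$ and $\theta\rho(x)\subseteq\rho'(x)$ for all $x$. For variables this is the hypothesis.

Let $\alpha\in[\![MN]\!]^r_{\sigma,\rho}$ be witnessed by $A$, and let $\alpha'\in\theta\{\alpha\}$. Since $R$ is a tolerance, $N\sigma\mathrel RN\sigma'$. By induction, $(N\sigma',\theta A)\alpha'\in[\![M]\!]^{r+\kappa}_{\sigma',\rho'}$ and $|\theta A|\subseteq[\![N]\!]^{r+\kappa}_{\sigma',\rho'}$. So $\theta A$ is a witness for $\alpha'$.

Let $(u,A)\alpha\in[\![\lambda x.M]\!]^r_{\sigma,\rho}$ and $u\mathrel Ru'$. Lemma 2.6 gives $\theta{\downarrow_r}|A|\subseteq{\downarrow_{r+\kappa}}|\theta A|$. The induction hypothesis therefore applies with $x$ assigned $(u,{\downarrow_r}|A|)$ on the left and $(u',{\downarrow_{r+\kappa}}|\theta A|)$ on the right. This proves (5).

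Now write $t,t'$ as in (1), and apply (5) to $Gy_1\cdots y_k$ with the $y_i$ fresh. Assign $(P_i,[\![P_i]\!]^r)$ to $y_i$ on the left and $(Q_i,[\![Q_i]\!]^{r+\kappa})$ on the right. This is permitted because Lemma 2.5 and (5) give $\theta[\![P_i]\!]^r=\theta[\![Q_i]\!]^r\subseteq[\![Q_i]\!]^{r+\kappa}$. ∎

**Theorem 2.8.** *If $\varphi$ is a $\kappa$-valuation for $E$, then:*

(i) *$\kappa L>1$;*

(ii) *$|\varphi(\vec t)-\varphi(\vec u)|\le\kappa\,d(\Omega\vec t,\Omega\vec u)$ for all $\vec t,\vec u\in\mathbb L^3$.*

*Proof.* Let $O=[\emptyset]$, and let $o$ be the small set of tokens whose types are all $O$. Then $\theta O=O$ and $\theta o=o$. Hence the token

$$\tau=(\mathsf I,[o])(\mathsf I,O)(\mathsf I,O)\cdots$$

belongs to $\theta\{\tau\}$. For every $r>0$ it lies in $[\![\mathsf T]\!]^r$ and not in $[\![\mathsf F]\!]^r$. By (4), it lies in $[\![\Omega\vec t\,]\!]^r$ exactly when $\varphi(\vec t)<r$. Lemma 2.7 gives

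$$\tau\in[\![t]\!]^r,\quad t\mathrel Rt',\quad 0<r\le1\quad\Longrightarrow\quad\tau\in[\![t']\!]^{r+\kappa}. \tag{6}$$

(i) If $\kappa L\le1$, apply (6) with $r=\kappa,2\kappa,\dots,L\kappa$ along a shortest path from $\mathsf T$ to $\mathsf F$. This puts $\tau$ in an interpretation of $\mathsf F$, a contradiction.

(ii) Let $m=d(\Omega\vec t,\Omega\vec u)$ be finite, and suppose that $r=\varphi(\vec u)-m\kappa$ exceeds $\varphi(\vec t)$. Then $r>0$ and $\tau\in[\![\Omega\vec t\,]\!]^r$. Applying (6) $m$ times gives $\tau\in[\![\Omega\vec u]\!]^{\varphi(\vec u)}$, which is false. The claim follows by symmetry. ∎

## 3. On the equational inconsistency of the connected ordered models

### 3.1. Pointed models

Three explicit equations already answer the question of Honsell and Plotkin.

**Theorem 3.1.** *The equations*

$$\Omega\mathsf Txx=\mathsf T,\qquad\Omega\mathsf Fxx=\mathsf F,\qquad\Omega\mathsf T\mathsf T\mathsf F=\Omega\mathsf F\mathsf T\mathsf F$$

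*are consistent with $\lambda\beta\eta$ and have no non-trivial pointed ordered model.*

*Proof.* Suppose $L<\infty$. Give the value $0$ to all triples $(\mathsf T,t,t)$, the value $1$ to all triples $(\mathsf F,t,t)$, and the value $1/2$ to $(\mathsf T,\mathsf T,\mathsf F)$ and $(\mathsf F,\mathsf T,\mathsf F)$. Triples of the first two kinds are at distance $L$ from each other. Those of the third kind are at distance at least $L/2$ from the others, since $\max\{d(\mathsf T,t),d(\mathsf F,t)\}\ge L/2$. We obtain a $(1/L)$-valuation, contrary to Theorem 2.8(i).

In a pointed ordered model, let $c$ be the common value in the third equation. Then $\mathsf T=\Omega\mathsf T\bot\bot\le c$, and likewise $\mathsf F\le c$. Hence $c=\Omega\mathsf T\mathsf T\mathsf F\le\Omega\mathsf Tcc=\mathsf T$, and likewise $c\le\mathsf F$. So $\mathsf T=\mathsf F$. ∎

### 3.2. The interval equations

Number the rationals in $[0,1]$ effectively and without repetition. For such a rational $a$, let $\hat a$ be the numeral of its number, and put $c_a\equiv\Omega\,\hat a\,\mathsf I\,\mathsf I$. The *interval equations* are

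$$\Omega\,\hat a\,x\,x=c_a,\qquad\Omega\,\hat a\,c_a\,c_b=c_{(3a+b)/4},\qquad c_0=\mathsf T,\qquad c_1=\mathsf F,$$

where $a,b$ range over $\mathbb Q\cap[0,1]$.

**Lemma 3.2.** *The interval equations are consistent with $\lambda\beta\eta$.*

*Proof.* Suppose $L<\infty$. The $c_a$ are distinct in $\mathbb L$ by the Church–Rosser theorem, so we may put

$$\mu=\sup_{a\ne b}\frac{|a-b|}{d(c_a,c_b)}\in(0,1],\qquad\kappa=\max\{\mu/2,\,1/L\}.$$

Define $\varphi_0(\hat a,t,t)=a$ and $\varphi_0(\hat a,c_a,c_b)=(3a+b)/4$. These clauses agree where they overlap. We check the Lipschitz condition in three cases.

- Triples with different first entries are at distance $L$, and their values differ by at most $1$.
- The triples $(\hat a,t,t)$ and $(\hat a,c_a,c_b)$ are at distance at least $d(c_a,c_b)/2$. Their values differ by $|a-b|/4\le\mu\,d(c_a,c_b)/4$.
- The values of $(\hat a,c_a,c_b)$ and $(\hat a,c_a,c_{b'})$ differ by at most $\mu\,d(c_b,c_{b'})/4$.

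So $\varphi_0$ extends to a $\kappa$-valuation. Theorem 2.8(ii) gives $|a-b|\le\kappa\,d(c_a,c_b)$ for all $a,b$, that is, $\mu\le\kappa$. Since $\mu>\mu/2$, this forces $\kappa=1/L$, contrary to Theorem 2.8(i). ∎

**Lemma 3.3.** *In a non-trivial ordered model of the interval equations, $\mathsf T$ and $\mathsf F$ lie in different components.*

*Proof.* Write $x\frown y$ if $x$ and $y$ have both a common lower bound and a common upper bound. This is a tolerance containing the order. Let $\delta$ be its distance. If $l\le x,y\le h$, then

$$c_a=\Omega\,\hat a\,l\,l\le\Omega\,\hat a\,x\,y\le\Omega\,\hat a\,h\,h=c_a.$$

Thus $x\frown y$ implies $\Omega\,\hat a\,x\,y=c_a$.

Given a path $c_a=x_0\frown\dots\frown x_m=c_b$, the elements $\Omega\,\hat a\,x_i\,x_{m-i}$ for $0\le i\le\lfloor m/2\rfloor$ form a path from $c_{(3a+b)/4}$ to $c_a$. Hence

$$\delta(c_a,c_{a+(b-a)/4})\le\delta(c_a,c_b)/2. \tag{7}$$

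Suppose $\ell=\delta(\mathsf T,\mathsf F)$ is finite. Then all distances are at most $\ell$. Choose $k$ with $2^k>\ell$ and put $\varepsilon=4^{-k}$. Iterating (7) gives $c_a=c_{a+\varepsilon(b-a)}$ for all $a,b$. Taking $b=a\pm1/2$, we obtain $c_a=c_{a+\varepsilon/2}$ for $a\le1/2$ and $c_a=c_{a-\varepsilon/2}$ for $a\ge1/2$. Therefore $\mathsf T=c_0=c_{1/2}=c_1=\mathsf F$, and the model is trivial. ∎

### 3.3. Reduction to one equation

**Lemma 3.4.** *Let $(P_n=Q_n)_{n\in\mathbb N}$ be a computable sequence of closed equations, jointly consistent with $\lambda\beta\eta$. Then some closed equation consistent with $\lambda\beta\eta$ implies all of them over $\lambda\beta$.*

*Proof.* By λ-definability and the existence of a self-interpreter [2, §8.1], there are closed terms $P_*,Q_*$ with $P_*\underline n=_\beta P_n$ and $Q_*\underline n=_\beta Q_n$.

For a machine index $e$, construct a closed term $H_e$ such that $H_e\underline n$ converts to $\mathsf T$ if machine $e$ halts within $n$ steps, and to $\mathsf F$ otherwise. Using pairing and a fixed point, construct $S_e$ with

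$$S_e\,f\,n=_\beta H_e\,n\,\mathsf I\,\big(\mathsf{pair}\,(fn)\,(S_e\,f\,(\mathsf{succ}\,n))\big).$$

Let $\mathcal E_e$ be the equation $S_eP_*\underline0=S_eQ_*\underline0$. It is computable from $e$. By Kleene's recursion theorem, there is an $e$ whose machine halts if and only if $\lambda\beta\eta+\mathcal E_e$ proves $\mathsf T=\mathsf F$.

If this machine halted, the two sides of $\mathcal E_e$ would convert to finite lists of the same length, with entries $P_n$ and $Q_n$ respectively. Then $\mathcal E_e$ would follow from the given equations and be consistent, a contradiction. So the machine does not halt, and $\mathcal E_e$ is consistent. Both lists are then infinite, and projecting $\mathcal E_e$ yields every $P_n=Q_n$. ∎

**Theorem 3.5.** *There is a closed equation $P=Q$, consistent with $\lambda\beta\eta$, with the following properties.*

(i) *In every non-trivial ordered model of $P=Q$, distinct closed $\beta\eta$-normal forms lie in different components. In particular, the model is not connected.*

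(ii) *Let $\mathcal T$ be a maximal consistent λ-theory containing $P=Q$. In every non-trivial ordered model of $\mathcal T$, closed terms $M\ne_{\mathcal T}N$ lie in different components.*

*Proof.* Apply Lemma 3.4 to the closures of the interval equations, which are consistent by Lemma 3.2. By Lemma 3.3, $\mathsf T$ and $\mathsf F$ lie in different components of every non-trivial ordered model of the resulting equation.

(i) By Böhm's theorem [2, Theorem 10.4.2], some term sends the two normal forms to $\mathsf T$ and $\mathsf F$. They therefore cannot share a component.

(ii) By maximality, $\mathcal T+(M=N)$ is inconsistent. So, modulo $\mathcal T$, there is a chain from $\mathsf T$ to $\mathsf F$ of steps of the form (1), using the pairs $(M,N)$ and $(N,M)$. If $M$ and $N$ shared a component, the whole chain, interpreted in any environment, would lie in one component. ∎

Maximal consistent extensions exist by Zorn's lemma, so Theorem A follows.

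## 4. Subtractivity and fixed points

The following notion comes from [3], except that we allow polynomials and an arbitrary base point. An algebra is *$n$-subtractive at an element $0$*, where $n\ge2$, if it has binary polynomials $s_1,\dots,s_{n-1}$ such that, for every $x$,

$$0=s_1(x,x),\qquad s_i(x,0)=s_{i+1}(x,x)\ \ (1\le i\le n-2),\qquad s_{n-1}(x,0)=x. \tag{S}$$

We first show that these identities shorten paths.

**Lemma 4.1.** *Let $d$ be the distance of a tolerance on an algebra which is $n$-subtractive at $0$. If $d(0,x)$ is finite, then $d(0,x)\le2^{n-1}-1$.*

*Proof.* Put $e_0(x)=0$ and $e_i(x)=s_i(x,0)$, so that $e_{i-1}(x)=s_i(x,x)$. We prove by induction on $i$ that

$$d(0,x)\le2^i\quad\Longrightarrow\quad d(0,e_i(x))\le2^i-1.$$

This is clear for $i=0$. For $i>0$, choose $y$ within distance $2^{i-1}$ of both $0$ and $x$. Then

$$d(0,e_i(x))\le d(0,e_{i-1}(y))+d(s_i(y,y),s_i(x,0))\le(2^{i-1}-1)+2^{i-1}.$$

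Since $e_{n-1}$ is the identity, no element is at distance exactly $2^{n-1}$ from $0$. Hence none is at a greater finite distance. ∎

The next proof shortens a path with indeterminate vertices. It then uses fixed points to make the short path determine those vertices.

**Theorem 4.2.** *A combinatory algebra which is $n$-subtractive at some element, for some $n$, is trivial.*

*Proof.* Let $\mathbf A$ be $n$-subtractive at $0$, let $z\in A$, and put $g=2^{n-1}-1$. We show that $z=0$.

Let $\mathbf B$ be the algebra of polynomial functions $A^{2g}\to A$, with pointwise operations. It contains $\mathbf A$ as the constant functions and satisfies (S). Name the coordinate functions $u_1,\dots,u_g,v_1,\dots,v_g$, and put

$$\vec w=(\vec u,\vec v),\qquad\vec p=(0,v_1,\dots,v_g),\qquad\vec q=(u_1,\dots,u_g,z).$$

Consider all pairs

$$\big(t(\vec u,\vec v,\vec p,\vec q,\vec w),\ \ t(\vec v,\vec u,\vec q,\vec p,\vec w)\big),$$

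where $t$ is a polynomial of $\mathbf A$ in $6g+2$ variables. They form a tolerance on $\mathbf B$. Indeed, polynomials using only the last block give reflexivity, exchanging blocks gives symmetry, and compatibility is immediate. In this tolerance,

$$0,\ u_1,\ v_1,\ u_2,\ v_2,\ \dots,\ u_g,\ v_g,\ z$$

is a path. By Lemma 4.1 there is also a path $0=y_0,y_1,\dots,y_g=z$ in $\mathbf B$, with repetitions allowed. So there are polynomials $t_1,\dots,t_g$ such that, for every value of $\vec w$ in $A^{2g}$,

$$y_{j-1}(\vec w)=t_j(\vec u,\vec v,\vec p,\vec q,\vec w),\qquad y_j(\vec w)=t_j(\vec v,\vec u,\vec q,\vec p,\vec w). \tag{8}$$

By Lemma 1.1, choose $f_1,\dots,f_g\in A$ such that, for all $\vec a,\vec b\in A^{g+1}$ and $\vec c\in A^{2g}$,

$$f_j\,\vec a\,\vec b\,\vec c=t_j\big((f_i\,\vec a\,\vec b\,\vec c)_{i},\ (f_i\,\vec b\,\vec a\,\vec c)_{i},\ \vec a,\ \vec b,\ \vec c\big). \tag{9}$$

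By Lemma 1.1 again, fix a value of $\vec w$ in $A^{2g}$ solving the system

$$u_j=f_j\,\vec p\,\vec q\,\vec w,\qquad v_j=f_j\,\vec q\,\vec p\,\vec w\qquad(1\le j\le g). \tag{10}$$

Unfolding (10) by (9) and comparing with (8), we find

$$u_j=y_{j-1}(\vec w),\qquad v_j=y_j(\vec w).$$

Thus both $\vec p$ and $\vec q$ equal $(y_0(\vec w),\dots,y_g(\vec w))$. Since $\vec p=\vec q$, equations (10) give $u_j=v_j$ for every $j$. Hence $0=y_0(\vec w)=\dots=y_g(\vec w)=z$. ∎

**Corollary 4.3.** *For no $n\ge2$ does a non-trivial combinatory algebra have polynomials satisfying* (M). *In particular, these identities are inconsistent with the λ-calculus for every $n$.*

*Proof.* As observed in [3], the operations $s_i(x,y)=m_i(0,y,x)$ would satisfy (S), for any choice of $0$. Apply Theorem 4.2. For the last statement, use the open term model. ∎

## 5. On the order-completeness of λ-calculus

### 5.1. Absolute unorderability

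The passage from identities to orderings follows the method of [12] and [3]. We first disprove Plotkin's conjecture, even in the version localised at one element.

**Theorem 5.1.** *Let $\mathbf A$ be a non-trivial combinatory algebra and $a\in A$. Then $\mathbf A$ embeds in an ordered combinatory algebra in which $a$ is not maximal.*

*Proof.* Let $\mathbf B$ be the algebra of unary polynomial functions of $\mathbf A$. For every binary polynomial $s$, relate $x\mapsto s(x,a)$ to $x\mapsto s(x,x)$. This relation is reflexive and compatible, so its transitive closure $\preceq$ is a compatible preorder. Taking $s(x,y)=y$ gives $a\preceq\mathrm{id}$.

A chain witnessing $\mathrm{id}\preceq a$, read backwards, would give (S) with $0=a$. Theorem 4.2 excludes this. So $a<\mathrm{id}$ in the ordered quotient of $\mathbf B$ by ${\preceq}\cap{\succeq}$. Finally, $f\preceq f'$ implies $f(a)=f'(a)$, so distinct constants remain distinct in the quotient. ∎

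### 5.2. Ordered models with a prescribed theory

**Theorem 5.2.** *Every consistent λ-theory $\mathcal T$ is the theory of a countable order-extensional model without maximal or minimal elements.*

*Proof.* Split the variables into three sequences $l_k,h_k,z_k$ ($k\in\mathbb N$). List all terms as $M_0,M_1,\dots$, with repetitions allowed, so that the free variables of $M_k$ have indices below $k$. Call $(l_k,M_k)$ the *generator* of $l_k$, and $(M_k,h_k)$ the generator of $h_k$.

Write $M\preceq N$ if a finite chain leads from $M$ to $N$ in which every step is a $\mathcal T$-equality or has the form $GP\to GQ$ for a generator $(P,Q)$. This is a compatible preorder on $\mathcal M_{\mathcal T}$. The quotient $\mathcal M$ by ${\preceq}\cap{\succeq}$ is an ordered λ-algebra.

For a set $X$ of variables among the $l_i,h_i$, define a substitution $\pi_X$ by recursion on indices. It fixes every $z_i$ and every member of $X$, and sends any other $l_i$ or $h_i$ to $M_i\pi_X$. It therefore turns the generator of each variable outside $X$ into a pair of identical terms.

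*(a) Closed equations.* If $M,N$ are closed and $M\preceq N$, applying $\pi_\emptyset$ to a chain gives $M=_{\mathcal T}N$. So $\mathcal M$ satisfies exactly the closed equations of $\mathcal T$.

*(b) Order-extensionality.* Suppose $MU\preceq NU$ for all $U$. Choose $k$ above the indices of the free variables of $M$ and $N$, and put $X=\{l_i,h_i:i<k\}$. Apply $\pi_X$ to a chain from $Mz_k$ to $Nz_k$. The endpoints are unchanged. The new chain uses only generators of index below $k$, in which $z_k$ is not free.

For a side $P$ of such a generator we have $\lambda z_k.GP=_\beta(\lambda yz_k.Gy)P$, with $y$ fresh. We may therefore abstract $z_k$ throughout the chain, obtaining $\mathbf 1M\preceq\mathbf 1N$. Thus $\mathcal M$ is an order-extensional model, and by (a) its theory is $\mathcal T$.

*(c) No extremal elements.* We have $l_k\preceq M_k\preceq h_k$. Suppose $h_k\preceq M_k$. Apply $\pi_{\{h_k\}}$ to a witnessing chain and put $Z\equiv M_k\pi_{\{h_k\}}$, a term in which $h_k$ is not free. We obtain a chain from $h_k$ to $Z$ whose steps, apart from $\mathcal T$-equalities, are $G_iZ\to G_ih_k$. There is at least one such step, because $\mathcal T$ is consistent.

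Number these steps backwards and put $s_i(x,y)=(\lambda h_k.G_i)xy$. Substituting arbitrary terms for $h_k$ shows that these polynomials satisfy (S) in $\mathcal M_{\mathcal T}$ with $0=Z$. This contradicts Theorem 4.2.

If $M_k\preceq l_k$, applying $\pi_{\{l_k\}}$ and reversing the chain leads to the same contradiction. Hence $l_k<M_k<h_k$ in $\mathcal M$ for every $k$. ∎

A poset is *$\omega$-complete* if every ascending sequence has a supremum. No least element is required. A map is *continuous* if it preserves these suprema.

**Theorem 5.3.** *Every consistent λ-theory $\mathcal T$ is the theory of a non-discrete, $\omega$-complete, order-extensional model with continuous application.*

*Proof.* Repeat the preceding construction with the same generators and uncountably many extra variables, all fixed by the substitutions $\pi_X$. Arguments (a) and (c) give a non-discrete ordered λ-algebra $\mathcal N$ whose closed equations are those of $\mathcal T$.

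Let $\widehat{\mathcal N}$ consist of the downward closures of ascending sequences in $\mathcal N$, ordered by inclusion. The union of an ascending sequence of such sets is directed and has a countable cofinal subset, so it again belongs to $\widehat{\mathcal N}$. Define

$${\downarrow}\{M_i\}_i\cdot{\downarrow}\{N_i\}_i={\downarrow}\{M_iN_i\}_i .$$

This is the downward closure of the set of all products, so it is well defined and continuous. The axioms for $K$ and $S$ hold termwise. Constant sequences embed $\mathcal N$, so $\widehat{\mathcal N}$ is a non-discrete ordered λ-algebra with the same closed equations.

Suppose that $a={\downarrow}\{M_i\}_i$ and $b={\downarrow}\{N_i\}_i$ satisfy $ac\subseteq bc$ for all $c$. Choose an extra variable $z$ which is free in none of the $M_i,N_i$. For each $i$ there is a $j$ with $M_iz\preceq N_jz$. Since $z$ occurs in no generator, abstraction as in (b) gives $\mathbf 1M_i\preceq\mathbf 1N_j$. Hence $\mathbf 1a\subseteq\mathbf 1b$, and $\widehat{\mathcal N}$ is an order-extensional model with theory $\mathcal T$. ∎

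Theorems 5.1–5.3 prove Theorem B. By Theorem 3.5, the models in Theorems 5.2 and 5.3 cannot in general be chosen pointed, or even connected.

## References

1. J. Baeten and B. Boerboom. Ω can be anything it should not be. *Indag. Math.* 41 (1979), 111–120.
2. H. P. Barendregt. *The Lambda Calculus: Its Syntax and Semantics.* Revised edition, North-Holland, 1984.
3. A. Carraro and A. Salibra. Ordered models of the lambda calculus. *Log. Methods Comput. Sci.* 9(4:21) (2013), 1–29.
4. J. Hagemann and A. Mitschke. On $n$-permutable congruences. *Algebra Universalis* 3 (1973), 8–12.
5. F. Honsell and G. D. Plotkin. On the completeness of order-theoretic models of the λ-calculus. *Inform. and Comput.* 207 (2009), 583–594.
6. F. Honsell and S. Ronchi Della Rocca. An approximation theorem for topological lambda models and the topological incompleteness of lambda calculus. *J. Comput. System Sci.* 45 (1992), 49–75.
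7. G. Jacopini. A condition for identifying two elements of whatever model of combinatory logic. In *λ-Calculus and Computer Science Theory*, LNCS 37, Springer, 1975, 213–219.
8. J.-L. Krivine. *Lambda-Calculus, Types and Models.* Ellis Horwood, 1993.
9. E. J. McShane. Extension of range of functions. *Bull. Amer. Math. Soc.* 40 (1934), 837–842.
10. G. D. Plotkin. On a question of H. Friedman. *Inform. and Comput.* 126 (1996), 74–77.
11. A. Salibra. Topological incompleteness and order incompleteness of the lambda calculus. *ACM Trans. Comput. Log.* 4 (2003), 379–401.
12. P. Selinger. Order-incompleteness and finite lambda reduction models. *Theoret. Comput. Sci.* 309 (2003), 43–63.
13. D. Scott. Continuous lattices. In *Toposes, Algebraic Geometry and Logic*, Lecture Notes in Math. 274, Springer, 1972, 97–136.
14. A. Visser. Numerations, λ-calculus and arithmetic. In *To H. B. Curry: Essays on Combinatory Logic, Lambda Calculus and Formalism*, Academic Press, 1980, 259–284.
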